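# Global regularity for the logarithmically supercritical wave equation in three dimensions without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tao proved that $u_{tt}-\Delta u+u^5\log(2+u^2)=0$ on $\mathbb R^{1+3}$ has global smooth solutions for radial data. We remove the symmetry assumption. For radial data we allow the factor $\log^c(2+u^2)$ for every $c<2$, improving the known range $c\le 4/3$. Both results follow from a pointwise bound for the energy-critical problem that is only singly exponential in the energy.

## 1. Introduction

Consider real solutions of
$$u_{tt}-\Delta u+f(u)=0\quad\text{on }\mathbb R\times\mathbb R^3.\tag{1}$$
Put $F(s)=\int_0^sf$. The conserved energy is $\int \frac12u_t^2+\frac12|\nabla u|^2+F(u)\,dx$. For the energy-critical nonlinearity $f=u^5$, global regularity is due to Struwe [St] for radial data and to Grillakis [G] in general. The best results we know just beyond this case are the following.

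- **Radial data.** Tao [T2] proved global regularity for $f=u^5\log(2+u^2)$. Shih [Sh] extended this to $u^5\log^c(2+u^2)$ with $c\le4/3$.
- **General data.** Roy [R] proved global regularity for $f=u^5(\log\log(10+u^2))^c$ with $c<8/225$.
- **Powers depending on the data.** Colombo and Haffter [CH] treated $f=|u|^{4+\delta}u$ with $\delta$ small in terms of the data. For large energy $E_0$, their threshold is at most of order $E_0^{-352}$.

Tao suggested in [T2] that some version of his theorem should hold without symmetry. For his equation this has remained open. Bulut and Dodson [BD], who treat partial symmetries in four dimensions, describe the non-radial logarithmic case as out of reach. In the opposite direction, blow-up occurs for certain supercritical defocusing systems in three dimensions [T3], and for real scalar equations in higher dimensions [CIP, SWZ].

We assume that, for some constant $\beta$,
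$$0\le 6F(s)\le sf(s)\le\beta F(s)\qquad(s\in\mathbb R).\tag{H}$$
This holds if $f=s^5g(s)$ with $g>0$ and $0\le sg'\le Cg$, because then $(sf)'=(6+sg'/g)f$. It covers all the logarithmic nonlinearities above.

**Theorem 1.** *Let $f$ be smooth and satisfy (H), and let the initial data be smooth. Assume one of the following.*

*(a) $F(s)=O\big(s^6\log|s|\,(\log\log|s|)^\gamma\big)$ as $|s|\to\infty$, for some $0\le\gamma<1/12$.*

*(b) The data are radial, and $F(s)=O(s^6\log^c|s|)$ as $|s|\to\infty$, for some $0<c<2$.*

*Then (1) has a unique global smooth solution. If the data are compactly supported, the solution is bounded on $\mathbb R^{1+3}$ and scatters in $\dot H^1\times L^2$.*

In particular, **Tao's equation is globally regular for all smooth data.** The main estimate is the following.

**Theorem 2.** *Let $f\in C^1$ satisfy (H). Let $u\in C^2([0,T]\times\mathbb R^3)$ be a compactly supported solution of (1) with energy at most $E$, where $E\ge3$. Suppose that*
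$$F(u)\le u^6\quad\text{on }[0,T]\times\mathbb R^3,\tag{2}$$
*and that the free wave with the same data at time $0$ is bounded by $B$ there. Then, with $C=C(\beta)$,*
$$\|u(T)\|_\infty\le (B+T^{-1/2})\exp\Big(\frac{CE^2}{(\log E)^{1/12}}\Big).$$
*If $u$ is radial, the exponential can be replaced by $\exp(CE\log^3E)$.*

For $f=u^5$ without symmetry, the pointwise bound that follows from Tao's spacetime estimate [T1] is doubly exponential in a power of $E$. Theorem 2 also improves the threshold in [CH].

**Corollary 3.** *Let $C_c^\infty$ data have energy $E_0$ for $f=|u|^{4+\delta}u$, and let their free evolution be bounded by $B_0$. There is an absolute $c_0>0$ such that the solution is global and bounded whenever $0\le\delta\le c_0/(E_0^2+\log(2+B_0))$.*

We do not claim that these exponents are optimal, and we do not treat any fixed power above five for all data.

**Method.** We use the key idea of Roy [R]. Under an a priori bound $|u|\le M$, a barely supercritical equation behaves like a critical one whose energy grows slowly with $M$. A quantitative critical estimate then bounds $M$ a posteriori. Roy applies this to a Strichartz norm, and passing from that norm to the amplitude costs an exponential. We estimate the amplitude directly from Kirchhoff's formula, in the manner of Jörgens [J] and Grillakis [G]. As in [T1, R], energy flux controls the distant part of the light cone.

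Heuristically, nonlinear amplification at a given scale requires potential energy at least $1/E$. The classical dilation identity [SS, BG] allows this on about $E^2$ dyadic scales. For Tao's equation $E^2\approx E_0^2\log M$, so this count just fails for large data.

The missing gain comes from an interaction Morawetz estimate with weight $|z|^2\log(1/|z|)$ in the velocity variable $x/t$. This weight has the right sign uniformly up to the speed of light. Interaction Morawetz estimates originate in [CKSTT], and Dodson [D] used a different one for the quintic wave equation. Our use of angular derivatives is in the spirit of Nakanishi [N].

## 2. Theorem 2 implies Theorem 1 and Corollary 3

We use the standard local theory [So]: solutions are unique, propagate with finite speed, and continue as long as they remain bounded. It therefore suffices to consider $C_c^\infty$ data and positive times.

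Let $E_0$ be the energy. Let $B_0$ bound the free evolution; it is finite by Sobolev embedding. Duhamel's formula gives $T_0=T_0(B_0,f)>0$ such that $|u|\le B_0+1$ for $t\le T_0$.

**Boundedness.** Let $M$ be the maximum of $|u|$ on a compact interval of existence $[0,T']$, attained at time $T$. We may assume that $M$ is large, so $T\ge T_0$.

By (H), $F(s)/s^6$ is nondecreasing in $|s|$ on each half-line. Hence $F(s)\le\lambda s^6$ for $|s|\le M$, where
$$\lambda=C\log M(\log\log M)^\gamma\ \text{ in case (a)},\qquad \lambda=C\log^cM\ \text{ in case (b)}.$$
The function $\lambda^{1/4}u$ solves (1) with potential $\lambda^{1/2}F(\lambda^{-1/4}\,\cdot)$. Both (H) and (2) hold for it, and its energy is $\lambda^{1/2}E_0$.

Apply Theorem 2 with $E=\lambda^{1/2}(3+E_0)$. In the two cases we get, respectively,
$$\log M\le C'+C'\log M\,(\log\log M)^{\gamma-1/12},$$
$$\log M\le C'+C'(\log M)^{c/2}(\log\log M)^3,$$
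where $C'=C'(E_0,B_0,f)$. Each inequality bounds $M$ independently of $T'$. So $u$ is global and bounded.

**Scattering.** Translate time so that $u$ is supported in $|x|<t$. By (8) and (9) below, $\int(te-x\cdot p+uu_t)\,dx$ is nonincreasing and dominates $t\int F(u)$. Thus $\int F(u(t))\,dx=O(1/t)$.

Since $u$ is bounded, $|f(u)|\le CF(u)^{1/6}u^4$. The Strichartz estimate [GV] on $J=[t_1,t_2]$ gives
$$\|u\|_{L^4_JL^{12}_x}\le CE_0^{1/2}+C\|f(u)\|_{L^1_JL^2_x}\le CE_0^{1/2}+Ct_1^{-1/6}\|u\|^4_{L^4_JL^{12}_x}.$$
For large $t_1$, continuity in $t_2$ yields $f(u)\in L^1([t_1,\infty);L^2)$. This implies scattering. ∎

**Proof of Corollary 3.** We may assume $\delta\le1$, so we can take $\beta=7$ and $T_0=(B_0+1)^{-3}$. Condition (2) holds as long as $|u|\le6^{1/\delta}$. During that time, Theorem 2 gives
$$|u|\le 2(B_0+1)^{3/2}\exp\big(C(3+E_0)^2\big).$$
For small $c_0$ this is less than $6^{1/\delta}$, and continuity finishes the proof. ∎

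## 3. Setting and flux estimates

The rest of the paper proves Theorem 2. Implicit constants depend only on $\beta$, and we may assume that $E$ is large.

We reverse time. Thus $B$ bounds the free wave with the data of $u$ at time $T$, and we must estimate $u$ at time $0$. The scaling $u\mapsto\lambda^{1/2}u(\lambda t,\lambda x)$, $F\mapsto\lambda^3F(\lambda^{-1/2}\,\cdot)$ preserves (H), (2) and the energy.

Put $W=F(u)^{1/6}$. By (H) and (2), $W$ is Lipschitz and
$$W\le|u|,\qquad |f(u)|\le\beta W^5,\qquad|\partial W|\lesssim|\partial u|\tag{3}$$
for every directional derivative $\partial$.

Write $\Box=\Delta-\partial_t^2$, abbreviate $F=F(u)$ and $f=f(u)$, and set
$$L=\tfrac12(u_t^2-|\nabla u|^2)-F,\quad e=u_t^2-L,\quad p=-u_t\nabla u,\quad\sigma=\nabla u\otimes\nabla u+L\,\mathrm{Id}.$$
Then $e$ is the energy density, $e_t+\operatorname{div}p=0$, and $p_t+\operatorname{div}\sigma=0$.

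Let $D_t=\{|x|<t\}$, $\omega=x/|x|$ and $\psi(x)=u(|x|,x)$. On $|x|=t$ we have $\nabla\psi=\nabla u+\omega u_t$, and therefore
$$e-p\cdot\omega=\tfrac12|\nabla\psi|^2+F,\qquad p-\sigma\omega=(e-p\cdot\omega)\,\omega-\psi_r\nabla\psi.\tag{4}$$
Integrating the energy identity over the cone gives $\int_{D_T}\frac12|\nabla\psi|^2+F(\psi)\le E$. Extending $\psi$ by $u(T,\cdot)$ and using Hardy's inequality gives $\int_{D_T}\psi^2/|x|^2\lesssim E$.

For any vertex $(t_*,x_*)$, let $S_r$ be the sphere $|x-x_*|=r$ at time $t_*+r$. The same flux bound and Kirchhoff's formula give
$$\int_0^{T-t_*}\!\!\int_{S_r}W^6\,dS\,dr\le E,\qquad|u(t_*,x_*)|\le B+C\int_0^{T-t_*}\!\!\int_{S_r}W^5\,dS\,\frac{dr}r.\tag{5}$$

Define
$$\varphi(t)=\int_{|x|=t}\Big(|\nabla\psi|^2+\frac{\psi^2}{t^2}+F(\psi)\Big)dS,\qquad q(t)=\frac1t\int_0^ts\varphi(s)\,ds,\qquad\nu=\frac qt+\varphi.$$
The flux bound and Fubini's theorem show that
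$$q\lesssim E,\qquad\int_0^T\nu\,dt\lesssim E,\qquad q(t)\lesssim\int_t^{2t}q(s)\frac{ds}s\quad(2t\le T).\tag{6}$$
The last bound uses that $tq(t)$ is nondecreasing.

Inside the cone, put
$$\xi=x/t,\qquad A=\mathrm{Id}-\xi\otimes\xi,\qquad Xu=u_t+\xi\cdot\nabla u,\qquad Yu=\nabla u+\xi u_t,$$
$$e_*=(Xu)^2+\nabla u\cdot A\nabla u+\frac{u^2}{t^2}+F,\qquad V(t)=\int_{D_t}F\,dx.$$
We have $0\le A\le\mathrm{Id}$, and
$$Yu=A\nabla u+\xi Xu,\qquad p-\xi e=-u_tYu+\xi L,$$
$$L=\tfrac12(Xu)^2-(Xu)\,\xi\cdot\nabla u-\tfrac12\nabla u\cdot A\nabla u-F.$$
Consequently
$$|Yu|^2\lesssim e_*,\qquad|p-\xi e|+|uu_t|/t\lesssim(e\,e_*)^{1/2}.\tag{7}$$

The next lemma is a form of the classical dilation estimate.

**Lemma 4.** $V(t)\le\int_{D_t}e_*\,dx\lesssim q(t)$.

*Proof.* The conservation laws give
$$\partial_t(te-x\cdot p+uu_t)+\operatorname{div}(tp-\sigma x-u\nabla u)=4F-uf\le0.\tag{8}$$
Integrating over the cone and using (4),
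$$\int_{D_t}(te-x\cdot p+uu_t)\le\int_{D_t}\big(|x|\psi_r^2+\psi\psi_r\big)\lesssim tq(t).$$
Substitute $u_t=Xu-\xi\cdot\nabla u$ in $uu_t$ and integrate by parts. The left side becomes
$$t\int_{D_t}\Big(\tfrac12(Xu)^2+\frac utXu+\frac{3u^2}{2t^2}+\tfrac12\nabla u\cdot A\nabla u+F\Big)-\frac12\int_{|x|=t}u^2.\tag{9}$$
The first three terms of the integrand sum to at least $\frac14(Xu)^2+\frac{u^2}{2t^2}$. Finally,
$$\int_{|x|=t}u^2=2\int_{D_t}\Big(\psi\psi_r+\frac{\psi^2}{|x|}\Big)\lesssim tq(t).\qquad∎$$

## 4. Traces on spheres

**Lemma 5.** *Let $S\subset\overline{D_t}$ be a sphere of radius $r$ with any centre. At time $t$,*
$$\int_SW^4\lesssim(EV(t))^{1/2},\tag{10}$$
$$\int_SW^3\lesssim(1+Eq(t))\,(r/E)^{1/2}.\tag{11}$$

*Proof.* Scale to $t=1$. Write $D=D_1$ and $W_s(\omega)=W(s\omega)$. By (3) and Lemma 4, $\int_D|\nabla W|^2\lesssim E$ and
$$\int_D\big(W^2+W^6+(1-|x|)|\nabla W|^2\big)+\int_{1/2}^1\|W_s\|_{H^1(\mathbb S^2)}^2\,ds\lesssim q.\tag{12}$$

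Uniformly in $S$, we have the trace inequality
$$\int_S|g|\lesssim\int_D(|g|+|\nabla g|).\tag{13}$$
To see this, extend $g$ to $W^{1,1}(\mathbb R^3)$ and integrate outward along rays from the centre of $S$.

Taking $g=W^4$ gives $\int_SW^4\lesssim V^{2/3}+(EV)^{1/2}$. Since $V\le E$, this proves (10).

For (11), put $P=1+Eq$ and $\mu=P/E\ge q$. By (10), $\int_SW^4\lesssim P^{1/2}$ for every sphere in $\overline D$. If $\mu\ge1$, Hölder's inequality gives $\int_SW^3\lesssim r^{1/2}P^{3/8}\le P(r/E)^{1/2}$.

So assume $\mu\le1$. Note that $\mu^{5/6}\le\mu^{1/2}\le PE^{-1/2}$. Let $x_0$ be the centre of $S$.

*Case 1: $r\ge1/8$.* By (13), it suffices to prove
$$N:=\int_D(W^3+W^2|\nabla W|)\lesssim PE^{-1/2}.$$
Put $w=P/E^2\le1/E$. First, (12) gives
$$\int_DW^3+\int_{|x|<1/2}W^2|\nabla W|\lesssim\mu^{1/2}+\mu^{5/6}.$$
Next, (10) on the spheres $|x|=s$ gives
$$\int_{1-w<|x|<1}W^2|\nabla W|\lesssim(wP^{1/2}E)^{1/2}=P^{3/4}E^{-1/2}.$$
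For $1/2\le s\le1$, the Gagliardo–Nirenberg inequality on $\mathbb S^2$ and (13) give
$$\|W_s\|_4^4\lesssim\|W_s\|_3^3\|W_s\|_{H^1}\lesssim N\|W_s\|_{H^1}.$$
Hence
$$\int_{1/2}^{1-w}\frac{\|W_s\|_4^4}{1-s}\,ds\lesssim N(\mu/w)^{1/2}=NE^{1/2}.$$
By Cauchy–Schwarz and (12), the integral of $W^2|\nabla W|$ over $1/2<|x|<1-w$ is $O((\mu NE^{1/2})^{1/2})$. Altogether,
$$N\lesssim PE^{-1/2}+(NPE^{-1/2})^{1/2}.$$
Since $N$ is finite, the claim follows.

*Case 2: $r<1/8$ and $|x_0|\le5/8$.* The ball $\Omega$ bounded by $S$ lies in $|x|\le3/4$. The divergence theorem, Hölder's inequality and (12) give
$$\int_SW^3\lesssim\frac1r\int_\Omega W^3+\int_\Omega W^2|\nabla W|\lesssim r^{1/2}(\mu^{1/2}+\mu^{5/6}).$$

*Case 3: $r<1/8$ and $|x_0|>5/8$.* Use polar angles $(\alpha,\phi)$ on $S$ with axis $x_0$. The caps $\sin\alpha\le1/E$ have area $O(r^2/E^2)$. By Hölder's inequality and (10), they contribute $O((r/E)^{1/2}P^{3/8})$.

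On $S$, the radius $s=|x|\in[1/2,1]$ satisfies $s^2=|x_0|^2+r^2+2r|x_0|\cos\alpha$. Thus
$$|ds|\approx r\sin\alpha\,d\alpha,\qquad dS\approx r\,|ds|\,d\phi.$$
For fixed $s$, the circle $S\cap\{|x|=s\}$ has angular radius $\vartheta$ as seen from the origin, where $r\sin\alpha\le\vartheta\le1/2$.

Integrate along meridians of $\mathbb S^2$, with polar angle $\vartheta'$, and use Hölder's inequality with exponents $(3,2,6)$:
$$\int_0^{2\pi}W_s^3(\vartheta,\phi)\,d\phi\lesssim\int_{\vartheta\le\vartheta'\le1}W_s^2\,(W_s+|\nabla_\omega W_s|)\frac{d\omega}{\vartheta'}\lesssim\|W_s\|_6^2\,\|W_s\|_{H^1}\,\vartheta^{-2/3}.$$
Now integrate in $s$, using the same exponents and (12). The rest of $S$ contributes at most
$$Cr\mu^{5/6}\Big(r^{-3}\int_{\sin\alpha\ge1/E}\frac{d\alpha}{\sin^3\alpha}\Big)^{1/6}\lesssim r^{1/2}\mu^{5/6}E^{1/3}=P^{5/6}(r/E)^{1/2}.\qquad∎$$

## 5. An interaction Morawetz estimate

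Set $R=E^{-1/10}$ and
$$\Xi(t)=\iint_{x,y\in D_t,\ |x-y|\le Rt}F(u(t,x))\,e(t,y)\,dx\,dy.$$
Lemma 4 and (6) give $\int_0^T\Xi\,dt/t\lesssim E^2$. We improve this by a logarithm on the open set $\mathcal G=\{t\in(0,T):q(t)<1\}$.

**Proposition 6.** $\displaystyle\int_{\mathcal G}\Xi(t)\,\frac{dt}t\lesssim\frac{E^2}{\log E}$.

### 5.1. A linear functional

For $\chi$ smooth on the closed unit ball, put
$$a=t\chi(x/t),\qquad b=\Box a=t^{-1}\mathsf b(\xi),\qquad\mathsf b=A_{ij}\partial_{ij}\chi,$$
and define
$$\mathcal M_t(\chi)=\int_{D_t}J^0\,dx,\qquad J^0=e\,a_t+p\cdot\nabla a-\tfrac12b\,uu_t+\tfrac14b_tu^2.$$
We have $e\,a_t+p\cdot\nabla a=e\chi+(p-\xi e)\cdot\nabla\chi$. So (7), Lemma 4 and $q\lesssim E$ give
$$\Big|\mathcal M_t(\chi)-\int_{D_t}e\,\chi(x/t)\,dx\Big|\lesssim(Eq(t))^{1/2}\|\chi\|_{C^3}.\tag{14}$$

Let $J=p\,a_t+\sigma\nabla a+\frac12b\,u\nabla u-\frac14u^2\nabla b$. The conservation laws give
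$$\partial_tJ^0+\operatorname{div}J=e\,a_{tt}+2p\cdot\nabla a_t+\sigma_{ij}\partial_{ij}a+\tfrac14b\,\Box(u^2)-\tfrac14u^2\Box b.$$
The first three terms sum to $t^{-1}\nabla^2\chi(Yu,Yu)+bL$. Also
$$L+\tfrac14\Box(u^2)=\tfrac12uf-F=:G,\qquad 2F\le G\le\beta F.$$
Using (4) for the boundary term $J^0-\omega\cdot J$, we obtain
$$\begin{aligned}\mathcal M_t'(\chi)={}&\int_{D_t}\Big(\frac{\nabla^2\chi(Yu,Yu)+\mathsf bG}t-\frac{u^2\,\Box b}4\Big)dx\\&+\int_{|x|=t}\Big(\chi\big(\tfrac12|\nabla\psi|^2+F\big)-\psi_r\nabla\psi\cdot\nabla\chi-\mathsf b\Big(\frac{\psi\psi_r}{2t}+\frac{\psi^2}{4t^2}\Big)\Big)dS.\end{aligned}\tag{15}$$
Here the prime denotes $d/dt$, and
$$t^3\Box b=A_{ij}\partial_{ij}\mathsf b-4\xi\cdot\nabla\mathsf b-2\mathsf b.\tag{16}$$
In particular,
$$|\mathcal M_t'(\chi)|\lesssim\nu(t)\|\chi\|_{C^4}.\tag{17}$$

### 5.2. The weight

For $|z|\le2$, put
$$\rho=(|z|^2+R^2)^{1/2},\qquad k(z)=-\rho^2\log\rho,\qquad\ell(z)=\log(3/\rho)\gtrsim1.$$
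Direct differentiation gives
$$|k|+|\nabla k|\lesssim1,\qquad\nabla^2k=2\ell\,\mathrm{Id}+O(1),\qquad|\nabla^jk|\lesssim\rho^{2-j}\quad(3\le j\le7).\tag{18}$$
Write $k_\eta(\xi)=k(\xi-\eta)$.

**Lemma 7.** *Uniformly for $|\eta|\le1$,*
$$\mathcal M_t'(k_\eta)\ge\frac1t\int_{D_t}\ell(\xi-\eta)\,F\,dx-C\nu(t).$$

*Proof.* Put $z=\xi-\eta$ and $\theta=\operatorname{tr}A\in[2,3]$. By (18), $\mathsf b=2\theta\ell+O(1)$. With (7), this gives
$$\nabla^2k(Yu,Yu)+\mathsf bG\ge\ell F-Ce_*.$$
By (16) and (18),
$$t^3\Box b=A_{ij}A_{mn}\partial_{ijmn}k+O(1/\rho).$$

We claim that the leading term is nonpositive. Write $k=\Psi(\rho^2)$ with $\Psi(s)=-\frac12s\log s$. The chain rule gives
$$A_{ij}A_{mn}\partial_{ijmn}k=4(\theta^2+2\operatorname{tr}A^2)\Psi''+16(\theta\,z\cdot Az+2|Az|^2)\Psi'''+16(z\cdot Az)^2\Psi''''.$$
Here $\Psi''=-\frac12\rho^{-2}$, $\Psi'''=\frac12\rho^{-4}$ and $\Psi''''=-\rho^{-6}$.

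Put $\alpha=z\cdot Az/\rho^2$. Since $\operatorname{tr}A^2\ge2$ and $|Az|^2\le z\cdot Az$,
$$\begin{aligned}\rho^2A_{ij}A_{mn}\partial_{ijmn}k&\le-2\theta^2-8+8\theta\alpha+16\alpha-16\alpha^2\\&=-2(\theta-2\alpha)^2-8(1-\alpha)^2\le0.\end{aligned}$$
Therefore $-u^2\Box b\ge-Cu^2/(t^3\rho)$.

For $1/2\le s\le1$, the function $|s\omega-\eta|^{-1}$ is uniformly bounded in $L^{3/2}(\mathbb S^2)$. The embedding $H^1\subset L^6$ then gives
$$\int_{\mathbb S^2}\frac{g^2}{|s\omega-\eta|}\,d\omega\lesssim\|g\|_{H^1(\mathbb S^2)}^2.\tag{19}$$
The same argument applies on the ball $|\xi|<1/2$. Since $e_*$ controls the angular derivatives everywhere, and the full gradient on that ball, Lemma 4 yields
$$\int_{D_t}\frac{u^2}{t^2\rho}\,dx\lesssim q(t).$$

Finally, $|\mathsf b|+\mathsf b^2\lesssim1/\rho$. By (19) and Cauchy–Schwarz, the boundary integral in (15) is $O(\varphi(t))$. ∎

### 5.3. Proof of Proposition 6

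For distributions $\mathcal U,\mathcal V$ supported in the closed unit ball, define
$$\langle\mathcal U,\mathcal V\rangle=\mathcal U\big(\eta\mapsto\mathcal V(k_\eta)\big).$$
This pairing is symmetric because $k$ is even. Put $I(t)=\langle\mathcal M_t,\mathcal M_t\rangle$.

For $t\in\mathcal G$, (14) and (18) show that $\eta\mapsto\mathcal M_t(k_\eta)$ is $O(E)$, with $C^3$ norm $O(ER^{-1}+E^{1/2}R^{-4})$. A second use of (14) gives $|I(t)|\lesssim E^2$.

For every $t$, (17) and (18) show that $\eta\mapsto\mathcal M_t'(k_\eta)$ has $C^3$ norm $O(R^{-5}\nu(t))=O(E^{1/2}\nu(t))$. Apply (14) at a time $s\in\mathcal G$, and then Lemma 7:
$$\langle\mathcal M_s,\mathcal M_t'\rangle\ge\frac1t\int_{D_s}\int_{D_t}\ell\Big(\frac xt-\frac ys\Big)F(u(t,x))\,e(s,y)\,dx\,dy-C_0E\nu(t).\tag{20}$$
This does not require $t\in\mathcal G$. So for any $s_1<s_2$ in $\mathcal G$, symmetry gives
$$I(s_2)-I(s_1)=\int_{s_1}^{s_2}\langle\mathcal M_{s_1}+\mathcal M_{s_2},\mathcal M_t'\rangle\,dt\ge-2C_0E\int_{s_1}^{s_2}\nu.$$
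Thus $\tilde I(t)=I(t)+2C_0E\int_0^t\nu$ is nondecreasing on the whole set $\mathcal G$. By (6), it is $O(E^2)$ there.

Now take $s=t$ in (20). Since $\ell(z)\ge\frac1{10}\log E$ for $|z|\le R$, we get
$$\tilde I'(t)\ge\frac{\log E}{5t}\,\Xi(t)\qquad(t\in\mathcal G).$$
Integrating over the components of $\mathcal G$ and summing proves the proposition. ∎

### 5.4. The gain in potential energy

**Lemma 8.** *If $q(t)\le E^{-9/10}$, then $V(t)\lesssim q(t)\big(\Xi(t)^{1/2}+E^{-1/4}\big)$.*

*Proof.* Scale to $t=1$. By (12) and Sobolev embedding, $\int_{|x|<1/2}W^6\lesssim q^3\le qE^{-1/4}$.

Cover $\mathbb S^2$ by caps $\mathcal C$ of radius $R/10$ with bounded overlap. Fix a cap and $s\in[1/2,1]$. Choose an interval of length $R/10$ in $[1/2,1]$ containing $s$. Let $\Omega$ be its product with $\mathcal C$ in polar coordinates.

The diameter of $\Omega$ is at most $R$, so $\int_\Omega W^6\cdot\int_\Omega|\nabla W|^2\lesssim\Xi$. Radial integration and $W^4\le W^2+W^6$ give
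$$\int_{\mathcal C}W_s^4\lesssim\int_\Omega\big(W^3|\nabla W|+R^{-1}W^4\big)\lesssim\Xi^{1/2}+q/R\le\Xi^{1/2}+E^{-4/5}.$$

Let $m$ be the mean of $W_s$ on $\mathcal C$. By (11),
$$m^3\lesssim R^{-2}(1+Eq)E^{-1/2}\lesssim E^{-1/5}.$$
The two-dimensional Gagliardo–Nirenberg and Poincaré inequalities, applied to $W_s-m$, give
$$\begin{aligned}\int_{\mathcal C}W_s^6&\lesssim\int_{\mathcal C}W_s^4\int_{\mathcal C}|\nabla_\omega W_s|^2+m^4\int_{\mathcal C}W_s^2\\&\lesssim(\Xi^{1/2}+E^{-1/4})\,\|W_s\|_{H^1(\mathcal C)}^2.\end{aligned}$$
Sum over the caps, integrate in $s$, and use (12). ∎

## 6. Proof of Theorem 2 for general data

By translation, it suffices to bound $u(0,0)$. Put
$$K=(\log E)^{1/12},\qquad T_1=\tfrac12(B+T^{-1/2})^{-2}.$$

**Step 1: choosing a scale.** Let $Z(t)=\Xi(t)$ if $q(t)\le E^{-9/10}$, and $Z(t)=1$ otherwise. By (6), the second set has $dt/t$-measure $O(E^{19/10})$.

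Put $H=Eq+Z\log E$ on $(0,T)$, and $H=0$ elsewhere. Proposition 6 and (6) give
$$\int_0^\infty H\,\frac{dt}t\lesssim E^2.$$
Lemmas 4 and 8 give $V\lesssim q\,(Z+E^{-1/2})^{1/2}$. Since $(\log E)^{1/4}=K^3$, it follows that
$$(EV)^{1/2}\lesssim K^{-3}(1+H)^{3/4}.\tag{21}$$

Apply the weak-type Hardy–Littlewood maximal inequality in the variable $\log t$. It gives a time $t_0$ with
$$T_1\exp(-CE^2/K)\le t_0\le T_1\tag{22}$$
such that
$$\int_{|\log(t/t_0)|\le h}H\,\frac{dt}t\le Kh\qquad\text{for all }h>0.\tag{23}$$
Rescale so that $t_0=1$. Then $T\ge2$ and $B\le1$. By (6) and (23),
$$1+Eq(t)\lesssim K\log(2/t)\lesssim Kt^{-1/4}\qquad(0<t\le1).\tag{24}$$

We also have $\int_{|t-1|\le h}H\,dt\lesssim Kh(1+h)^{1/2}$. For $h\le1/2$ this is immediate from (23). For larger $h$, (23) gives $\int_0^1H\,dt\lesssim K$ by dyadic summation, and $\int_1^{1+h}H\,dt\le K(1+h)\log(1+h)$.

So (21) and Hölder's inequality give
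$$\int_{(0,T)\cap\{|t-1|\le h\}}(EV)^{1/2}\,dt\lesssim\varepsilon h(1+h)^{1/2},\qquad\varepsilon:=K^{-9/4}.\tag{25}$$

**Step 2: a pointwise bootstrap.** Put $\Lambda=C_1(E\varepsilon)^{1/2}$, where $C_1$ is a large constant. We claim that
$$(1-t)^{1/2}|u(t,x)|<\Lambda\qquad\text{for }|x|\le t\le1.\tag{26}$$
The left side is continuous and vanishes at $t=1$. If (26) fails, choose a point of failure $(t_*,x_*)$ with $t_*$ maximal. Put $s=1-t_*\in(0,1]$.

All the spheres $S_r$ in (5) lie in the closed cone, so Lemma 5 applies to them. We split the Kirchhoff integral at $r=s/2$.

*The range $r\ge s/2$.* By Cauchy–Schwarz, the flux bound in (5), and (10), the contribution is at most
$$CE^{1/2}\Big(\int_{s/2}^{T-t_*}\big(EV(t_*+r)\big)^{1/2}\,\frac{dr}{r^2}\Big)^{1/2}.$$
Split into intervals $h\le r\le2h$ with $h=2^{j-1}s$, $j\ge0$. On each of them $|t_*+r-1|\le2h$. By (25), the inner integral is at most
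$$C\varepsilon\sum_hh^{-1}(1+h)^{1/2}\lesssim\varepsilon/s.$$
So this range contributes $O((E\varepsilon/s)^{1/2})$.

*The range $r\le s/2$.* The maximality of $t_*$ gives $W^2\le u^2\le2\Lambda^2/s$ on $S_r$. Also $t_*+r=1-s+r\ge r/s$. By (11) and (24), the contribution is at most
$$\frac{C\Lambda^2}s\int_0^{s/2}K\Big(\frac rs\Big)^{-1/4}\Big(\frac rE\Big)^{1/2}\frac{dr}r\lesssim\frac{\Lambda^2K}{(Es)^{1/2}}.$$

Multiply the Kirchhoff bound in (5) by $s^{1/2}$, and use $B\le1\le(E\varepsilon)^{1/2}$. We obtain
$$\Lambda\le C(E\varepsilon)^{1/2}+C\Lambda^2KE^{-1/2}=\Lambda\Big(\frac C{C_1}+CC_1K^{-1/8}\Big).$$
Take $C_1=4C$. For large $E$ this is a contradiction, which proves (26).

Undoing the scaling gives $|u(0,0)|\lesssim(E/t_0)^{1/2}$. Together with (22), this is the first bound of Theorem 2. ∎

## 7. Proof of Theorem 2 for radial data

Keep $T_1$ as above, and centre the cone on the axis of symmetry. Take $\lceil E\log^2E\rceil$ consecutive intervals descending from $2T_1$, each with endpoint ratio $2E^3$. By (6), one of them, say $[E^{-3}t_0,2t_0]$, satisfies $\int q\,dt/t\lesssim(\log E)^{-2}$. Here
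$$T_1\exp(-CE\log^3E)\le t_0\le T_1.$$
Rescale so that $t_0=1$. Then $B\le1$, and (6) gives $q\lesssim(\log E)^{-2}$ on $[E^{-3},1]$.

Fix $t$ in this interval. Put $v(r)=t^{1/2}u(t,tr)$ and $m(r)=(1-r)_++E^{-2}$. Lemma 4 and the energy bound give
$$\int_{1/2}^1v^2\,dr+\int_0^{1+E^{-2}}m\,(v')^2r^2\,dr\lesssim(\log E)^{-2}.$$
For $0<r\le1+E^{-2}$, Cauchy–Schwarz then yields
$$v(r)^2\lesssim\frac1{\log^2E}\Big(1+\int_{\min(r,1/2)}^{1+E^{-2}}\frac{dy}{y^2m(y)}\Big)\lesssim\frac{r^{-1}+\log E}{\log^2E}.$$
Therefore
$$u(t,x)^2\lesssim\frac1{|x|\log E}\qquad\text{for }E^{-3}\le t\le1,\quad|x|\le t+E^{-5}.\tag{27}$$

We claim that $(1-t)^{1/2}|u|<E$ on $\{0\le t\le1,\ |x|\le t+E^{-5}\}$. Otherwise, choose a point of failure $(t_*,x_*)$ with $t_*$ maximal, and put $s=1-t_*$. Then $|u|\lesssim Es^{-1/2}$ on $S_r$ for $r\le s/2$. Split the Kirchhoff integral in (5) into three ranges.

- The range $r\ge s/2$ contributes $O(E^{5/6}s^{-1/2})$, by Hölder's inequality and the flux bound.
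- The range $r\le sE^{-3}$ contributes $O\big((Es^{-1/2})^5(sE^{-3})^2\big)=O(E^{-1}s^{-1/2})$.
- In the remaining range $t_*+r\ge r/s\ge E^{-3}$, so (27) applies. The contribution is at most
$$\frac{CEs^{-1/2}}{\log^2E}\int_{sE^{-3}\le|y|\le s/2}\frac{dy}{|y|\,|x_*+y|^2}\lesssim\frac{Es^{-1/2}}{\log E},$$
because each dyadic shell contributes $O(1)$ to the integral.

Hence $E\lesssim E^{5/6}+E/\log E$, which is false for large $E$. This proves the claim, so $|u(0,x)|\le E$ for $|x|\le E^{-5}$.

For $|x|\ge E^{-5}$, the radial Sobolev inequality gives $|u(0,x)|\lesssim(E/|x|)^{1/2}\le E^3$. Undoing the scaling, $\|u(0)\|_\infty\lesssim E^3t_0^{-1/2}$. With the lower bound on $t_0$, this completes the proof of Theorem 2. ∎
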